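\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\LP}{\triangle}
\newcommand{\loc}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

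\title[Quasi-geostrophic equation at the critical exponent]
{The quasi-geostrophic equation with space-time white noise at the critical exponent $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the quasi-geostrophic equation on the two-dimensional torus, forced by space-time white noise, with dissipation of order $4/3$. This equation is scaling critical, so regularity structures and paracontrolled calculus do not apply, and no explicit invariant measure is available. For every sufficiently small, fixed noise intensity we bound the solutions of the mollified equation uniformly in the mollification and in time. Their limit points are global solutions, and no renormalization is needed. The resulting stationary solutions have the perturbation series as an asymptotic expansion to all orders, and they stay non-Gaussian at arbitrarily small scales. Zooming in gives a non-Gaussian, exactly scale-invariant solution on the plane. Uniqueness of the limit is not proved.
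\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and main results}
The dissipative quasi-geostrophic equation (QGE) models the temperature on the boundary of a rapidly rotating stratified fluid. The temperature $u$ is damped by a fractional Laplacian and transported by the velocity $R^\perp u$. This paper deals with the stochastic QGE
\begin{equation}\label{qge}
\partial_t u=-\Lambda^{\theta}u+R^\perp u\cdot\nabla u+\sigma\xi,
\qquad x\in\T^2=\R^2/\Z^2 .
\end{equation}
Here (i) $\Lambda=(-\Delta)^{1/2}$, (ii) $R^\perp=(R_2,-R_1)$ is built from the Riesz transforms, (iii) $\xi=\partial_tW$ is space-time white noise, with $W$ a cylindrical Wiener process, and (iv) $\sigma>0$ is a constant. The spatial mean decouples from the equation, so we take $u$ and $W$ to have mean zero.

For $\theta\le2$ the solution of the linear equation is only a distribution in $x$. Inahama and Sawano \cite{IS} solved \eqref{qge} locally in time for $7/4<\theta\le 2$ by paracontrolled calculus \cite{GIP}. They noted that the equation is subcritical in the sense of \cite{Hai} exactly when $\theta>4/3$, and they considered $\theta\le4/3$ out of reach. Forstner and Saal \cite{FS} extended the local theory to $\theta>4/3$ and proposed the endpoint as the next problem. From now on
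\[
\theta=4/3 .
\]
For this exponent the transformation
\begin{equation}\label{scal}
u(t,x)\longmapsto r^{1/3}u(r^{4/3}t,rx)
\end{equation}
preserves the equation, including the value of $\sigma$, and changes only the size of the torus. Thus the nonlinear term does not become weaker at small scales.

We need some notation. Fix a smooth radial $\zeta:\R^2\to[0,1]$ with $\zeta(k)=1$ for $|k|\le1/2$ and $\zeta(k)=0$ for $|k|\ge1$. Let $m(D)$ multiply $e^{2\pi i k\cdot x}$ by $m(k)$. For $\la=1,2,4,\dots$ put
\[
S_\la=\zeta(D/\la),\qquad H_\la=1-S_\la,\qquad \LP_\la=S_{2\la}-S_\la .
\]
We write $\cC^\alpha=B^\alpha_{\infty\infty}$, and we equip $\cB=B^{-1/3}_{2\infty}$ with the norm $\sup_\la\la^{-1/3}\|S_\la f\|_{L^2}$. Fix any $s\in(1/3,1/2)$. The symmetrized nonlinearity
\[
B(f,f')=\tfrac12\bigl(R^\perp f\cdot\nabla f'+R^\perp f'\cdot\nabla f\bigr)
\]
extends continuously to a map $H^{-s}\times H^{-s}\to H^{-3}$. This cancellation goes back to Resnick \cite{Res} and Marchand \cite{Mar}; see Lemma \ref{lem:B}.

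\begin{definition}\label{def:sol}
A \emph{solution} on $[0,\infty)$, or on $\R$, is a continuous $H^{-s}$-valued process $u$ with zero spatial mean such that
\begin{equation}\label{weak}
\sigma W_t:=u_t-u_0+\int_0^t\bigl(\Lambda^{4/3}u_r-B(u_r,u_r)\bigr)\,dr
\end{equation}
defines a cylindrical Wiener process $W$ whose increments after any time $t$ are independent of $(u_r)_{r\le t}$.
\end{definition}

Let $\chi\in C_c^\infty(\R^2)$ be real and even, with $|\chi|\le\chi(0)=1$. For $0<\ve<1$ let $\chi_\ve$ be $\chi(\ve D)$ followed by the removal of the mean. The mollified equation
\begin{equation}\label{moll}
\partial_tu^\ve=-\Lambda^{4/3}u^\ve+R^\perp u^\ve\cdot\nabla u^\ve+\sigma\chi_\ve\xi,
\qquad u^\ve_0=\chi_\ve u_0,
\end{equation}
has a unique global solution, which is smooth in $x$. We stress that $\sigma$ does not depend on $\ve$.

In the three theorems below, $\sigma_0,c,C$ are positive absolute constants. All three rest on a single deterministic inequality, Proposition \ref{prop:main}.

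\begin{theorem}\label{thm1}
Let $0<\sigma\le\sigma_0$, and let $u_0\in L^2+\cC^{\alpha}$, with $\alpha>-1/3$, have mean zero. Then the laws of $u^\ve$ are tight in $C([0,\infty),H^{-s})$, and every limit point as $\ve\to0$ is a solution on $[0,\infty)$ with initial value $u_0$. Moreover
\begin{equation}\label{gauss}
\sup_{\ve}\E\exp\bigl(c\,\sigma^{-2}\|u^\ve_t\|_{\cB}^2\bigr)\le C+C'e^{-t}\qquad(t\ge0),
\end{equation}
where $C'$ depends on $u_0,\sigma,\chi$. The limit points satisfy the same bound.
\end{theorem}

To obtain stationary solutions, take $u_0=0$ and put $u^\ve_t=0$ for $t<0$. Let $\vartheta$ be uniform on $[0,T]$ and independent of $W$. A \emph{stationary limit} is a limit point in law of $u^\ve_{\vartheta+\cdot}$ in $C(\R,H^{-s})$, as $\ve\to0$ and $T\to\infty$. The perturbation series of \eqref{qge} is $\sum_j\sigma^jY_j$, where
\[
I[F]_t=\int_{-\infty}^te^{-(t-r)\Lambda^{4/3}}F_r\,dr,\qquad
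Y_1=I[\xi],\qquad Y_n=\sum_{i+j=n}I[B(Y_i,Y_j)] .
\]
We measure random fields in the scale-invariant norms
\[
\tn{F}_p=\sup_{\la,t,x}\la^{-1/3}\|\LP_\la F(t,x)\|_{L^p(\Omega)} .
\]

\begin{theorem}\label{thm2}
Let $0<\sigma\le\sigma_0$. Stationary limits exist, and each of them has the following properties.
\begin{enumerate}
\item It is a solution $u$ on $\R$ whose law is invariant under translations of $t$ and $x$.
\item For all $n\ge0$ and $1\le p<\infty$ there are $\sigma_{n,p},C_{n,p}>0$, depending only on $n$ and $p$, such that
\[
\tn{u-\sigma Y_1-\dots-\sigma^nY_n}_p\le C_{n,p}\,\sigma^{n+1}\qquad\text{if }\sigma\le\sigma_{n,p}.
\]
\item There are fixed real even functions $\psi_1,\psi_2,\psi_3\in C_c^\infty(\R^2\setminus\{0\})$ such that
\[
\E\prod_{i=1}^3\bigl(\la^{-1/3}\psi_i(D/\la)u\bigr)(t,x)\ge c\,\sigma^4
\qquad\text{for all real }\la\ge C .
\]
\end{enumerate}
\end{theorem}

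By (3), the nonlinearity leaves a trace of the same relative size at every small scale. This leads to our last result. The meaning of a solution on the plane is spelled out in Section \ref{s8}.

\begin{theorem}\label{thm3}
For $0<\sigma\le\sigma_0$, equation \eqref{qge} has a solution on $\R\times\R^2$ which is not Gaussian and whose law is invariant under all translations and all scalings \eqref{scal}.
\end{theorem}

Two remarks explain the scope of these statements.

\begin{remark}
Smallness of $\sigma$ does not reduce the problem to a contraction. The critical H\"older space is $\cC^{-1/3}$, and $\|\LP_\la Y_1\|_{L^\infty}$ is of order $\la^{1/3}\sqrt{\log\la}$. So for every $\sigma>0$ there are regions, at arbitrarily small scales, where the nonlinear term dominates the dissipation. Subtracting terms of the perturbation series does not help, because they all scale in the same way.
\end{remark}

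\begin{remark}
We do not prove that the limit points are unique. Theorem \ref{thm2}(2) shows only that a stationary limit is determined by its noise up to $O(\sigma^n)$ for every $n$, whatever the mollifier and the subsequence. We also say nothing about large $\sigma$ or about $\theta<4/3$. Small $\sigma$ is equivalent to unit noise and large viscosity: a coefficient $K$ in front of $\Lambda^{4/3}$ corresponds to $\sigma=K^{-3/2}$.
\end{remark}

The closest earlier result on this equation is due to Hofmanov\'a, Luo, Zhu and Zhu \cite{HLZZ}, following \cite{HZZ}. By convex integration they construct infinitely many non-Gaussian weak solutions, including stationary ones, for every $\theta<3/2$. The existence of some weak solution is therefore known. Those solutions are not obtained as limits of \eqref{moll}, and we know of no earlier bound for \eqref{moll} that is uniform in $\ve$.

For critical equations with a Gaussian invariant measure, the theory of energy solutions gives existence and even uniqueness in law; see \cite{GJ,GPP} and the references there. This covers versions of QGE with a differentiated noise. It does not cover \eqref{qge}, whose nonlinearity does not conserve $\|\Lambda^{2/3}u\|_{L^2}$. Many other results on critical equations, such as \cite{CGT,CSZ,GR}, let the coupling constant vanish with $\ve$. In physics, scale-invariant states of randomly stirred fluids have long been predicted by the renormalization group \cite{DM,FNS}.

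Our proof constructs a Lyapunov functional, and it borrows several ideas. Splitting a solution into a large part of finite energy and a small rough part goes back to Calder\'on \cite{Cal}. For the singular stochastic Navier--Stokes equations such splittings were used by Hairer and Rosati \cite{HR}, and Hairer and Zhao \cite{HZ} built a Lyapunov function from one. Uniformly local energies are familiar from \cite{LR}. A translation-invariant convex constraint feels a velocity field only through its increments, as in \cite{KNV}. Counting eigenvalues with adapted dyadic partitions is the method of Birman and Solomyak \cite{BS}. What we add is a splitting into one piece for each scale, selected by convex duality, in which both the transport and the It\^o correction are bounded by the dissipation without logarithmic loss.

We write $A\lesssim A'$ if $A\le CA'$, and $A\sim A'$ if also $A'\lesssim A$. Implicit constants may depend on integrability and regularity exponents. Unless we say so, they do not depend on $\ve$, $\sigma$ or any frequency.

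Section \ref{s2} collects analytic tools and Section \ref{s3} explains the idea. The functional is defined in Section \ref{s4} and estimated in Section \ref{s5}. Sections \ref{s6}, \ref{s7} and \ref{s8} are probabilistic and prove the three theorems in turn.

\section{Preliminaries}\label{s2}

Functions on $\T^2$ are regarded as periodic functions on $\R^2$, and convolutions are taken over $\R^2$. Integrals in $x$ and the inner product $(\cdot,\cdot)$ are over $\T^2$. We put $\tau_yf=f(\cdot+y)$ and $\delta_yf=\tau_yf-f$. By Plancherel's theorem,
\begin{equation}\label{frac}
(f,\Lambda^{4/3}f')=c\int_{\R^2}(\delta_yf,\delta_yf')\,|y|^{-10/3}dy .
\end{equation}
The letters $\kappa,\la,\mu,\nu$ range over $1,2,4,\dots$. A \emph{$\la$-square} is a dyadic square of side $1/\la$, and $\av_Q$ is the average over $Q$. The spectrum of a function is the support of its Fourier transform.

\subsection{Local norms}
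Let $\phi_\la$ be the probability density on $\R^2$ proportional to $(1+|\la x|^2)^{-7}$. Set
\[
\loc f_\la=(\phi_\la*|f|^2)^{1/2},\qquad \|f\|_{(\la)}=\sup_x\,\loc f_\la(x).
\]

\begin{lemma}\label{lem:loc}
Let $\mu\ge\la$.
\begin{enumerate}
\item $\loc{\tau_yf}_\la\le(1+\la|y|)^7\loc f_\la$. Also $\|f\|_{(\la)}^2\sim\max_Q\av_Q|f|^2$, where $Q$ runs over the $\la$-squares. Hence $\|f\|_{(\la)}\lesssim\|f\|_{(\mu)}\lesssim(\mu/\la)\|f\|_{(\la)}$.
\item If $|\nabla^jm(k)|\lesssim_j(1+|k|)^{-j}$ for all $j\ge0$, then $\loc{m(D/\mu)f}_\la\lesssim\loc f_\la$.
\item If $f$ has spectrum in $\{|k|\le4\la\}$, then $|f|+\loc f_\mu\lesssim\loc f_\la$.
\item If $f$ has spectrum in $\{|k|\le4\mu\}$, then for all $z$ and $f'$
\[
\int|zff'|\lesssim\frac\mu\la\,\|z\|_{(\la)}\int\loc f_\mu\loc{f'}_\mu .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from $\phi_\la(x+y)\le(1+\la|y|)^{14}\phi_\la(x)$ and summation over squares.

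(2) Away from the origin the kernel of $m(D/\mu)$ is $O(|x|^{-2}|\mu x|^{-n})$ for every $n$. So for $\la$-squares $Q,Q'\subset\R^2$ the operator $1_Qm(D/\mu)1_{Q'}$ has $L^2$ norm $O((1+\la\operatorname{dist}(Q,Q'))^{-n})$; for squares that touch we use Plancherel's theorem. Now sum against the weight $\phi_\la(x-\cdot)$.

(3) Since $f=S_{8\la}f$, we have $|f|^2\lesssim\phi_\la*|f|^2$. Moreover $\phi_\mu*\phi_\la\lesssim\phi_\la$.

(4) On a $\mu$-square $Q$ we have $\sup_Q|f|\lesssim\inf_Q\loc f_\mu$ and $\av_Q|zf'|\lesssim\|z\|_{(\mu)}\inf_Q\loc{f'}_\mu$.
\end{proof}

We measure the oscillation of $f$ at scale $1/\mu$ by the function
\[
O_\mu f=\loc{H_\mu f}_\mu+\mu^{-1}\loc{\nabla S_\mu f}_\mu .
\]
We have $\LP_\mu=S_{2\mu}H_\mu$, $H_{2\mu}=H_{2\mu}H_\mu$ and $S_{4\mu}=S_\mu+S_{4\mu}H_\mu$. Hence Lemma \ref{lem:loc}(2) gives, for every constant $\ell$,
\begin{equation}\label{osc}
\loc{\LP_\mu f}_\mu+\loc{H_{2\mu}f}_\mu+\mu^{-1}\loc{\nabla S_{4\mu}f}_\mu
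\lesssim O_\mu f\lesssim\loc{f-\ell}_\mu .
\end{equation}

\subsection{Dissipation and oscillation}
A \emph{$\la$-weight} is a positive periodic function with $\omega(x+y)\le(1+\la|y|)^{10}\omega(x)$. Its reciprocal is also a $\la$-weight. Put $\|f\|_\omega^2=\int\omega|f|^2$. For $\mu\ge\la$ we have $\phi_\mu*\omega\sim\omega$, so that
\begin{equation}\label{wt}
\|\loc f_\mu\|_\omega\sim\|f\|_\omega .
\end{equation}
Define
\[
\cE_{\omega,\la}(f)=\int_{|y|\le1/\la}\|\delta_yf\|_\omega^2\,|y|^{-10/3}dy,\qquad
[f]_{\omega,\la}^2=\la^{4/3}\|f\|_\omega^2+\cE_{\omega,\la}(f).
\]
By \eqref{wt}, the multipliers of Lemma \ref{lem:loc}(2) are bounded for both $\|\cdot\|_\omega$ and $[\cdot]_{\omega,\la}$.

\begin{lemma}\label{lem:wt}
Let $\omega$ be a $\la$-weight. The following hold with constants independent of $\omega$.
\begin{enumerate}
\item $\sum_{\mu\ge\la}\mu^{4/3}\|O_\mu f\|_\omega^2\lesssim[f]_{\omega,\la}^2$.
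\item If $f$ has spectrum in $\{|k|\ge\la/2\}$, then $[f]_{\omega,\la}^2\lesssim\cE_{\omega,\la}(f)$.
\item If $|m|+\la^{-1}|\nabla m|\lesssim\omega$, then $[mf]_{1/\omega,\la}\lesssim[f]_{\omega,\la}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho$ be a smooth even probability density supported in the unit ball, and let $\varrho_\mu=\mu^2\varrho(\mu\,\cdot)$. Then $H_\mu f=m(D/\mu)(f-\varrho_\mu*f)$ with $m=(1-\zeta)/(1-\hat\varrho)$. Hence
\[
\|H_\mu f\|_\omega^2\lesssim\mu^2\int_{|y|\le1/\mu}\|\delta_yf\|_\omega^2\,dy,
\qquad
\sum_{\mu\ge\la}\mu^{4/3}\|H_\mu f\|_\omega^2\lesssim\cE_{\omega,\la}(f).
\]
Furthermore,
\[
\mu^{-1/3}\|\nabla S_\mu f\|_\omega\lesssim(\la/\mu)^{1/3}\la^{2/3}\|f\|_\omega
+\sum_{\la\le\nu<\mu}(\nu/\mu)^{1/3}\nu^{2/3}\|H_\nu f\|_\omega .
\]
Young's inequality for sequences and \eqref{wt} give (1). The first argument, with $\mu=\la$ and $\zeta(2\,\cdot)$ in place of $\zeta$, gives (2). For (3) use $\delta_y(mf)=\tau_ym\,\delta_yf+f\delta_ym$.
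\end{proof}

The next lemma is the counterpart for the dissipation of the $L^p$ norm.

\begin{lemma}\label{lem:p}
Let $p\ge2$ be even, let $v$ be smooth, and put $g=v^{p-1}$ and $\cD_*=(g,\Lambda^{4/3}v)$. Then
\begin{gather}
\|H_\nu v\|_{L^p}^p\lesssim\nu^{-4/3}\cD_*,\qquad
\|\LP_\nu g\|_{L^1}\lesssim\nu^{-2/3}\cD_*^{1/2}\|v\|_{L^p}^{p/2-1},\label{p1}\\
\sum_\mu\mu^{4/3}\int O_\mu g\;O_\mu R^\perp v\lesssim\cD_* .\label{p2}
\end{gather}
\end{lemma}

\begin{proof}
Let $f=|v|^{p/2-1}v$ and $\alpha=1-2/p$, so that $g=|f|^\alpha f$ and $v=|f|^{-\alpha}f$. Then
\begin{equation}\label{pow}
|\delta_yg|\sim|\delta_yf|(|f|+|\delta_yf|)^{\alpha},\qquad
|\delta_yv|\sim|\delta_yf|(|f|+|\delta_yf|)^{-\alpha},
\end{equation}
and $\delta_yg\,\delta_yv\ge0$. By \eqref{frac}, $\cD_*\sim\|\Lambda^{2/3}f\|_{L^2}^2$. In particular $\|\delta_yf\|_{L^2}^2\lesssim|y|^{4/3}\cD_*$. From \eqref{pow} we get $\|\delta_yv\|_{L^p}^p\lesssim\|\delta_yf\|_{L^2}^2$ and $\|\delta_yg\|_{L^1}\lesssim\|\delta_yf\|_{L^2}\|f\|_{L^2}^\alpha$. Integration against the kernels of $S_\nu$ and $\LP_\nu$ proves \eqref{p1}.

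For \eqref{p2} put $q_\mu(x)=(\int\phi_\mu(y)|\delta_yf(x)|^4dy)^{1/4}$. By \eqref{pow} and H\"older's inequality, at each point $x$,
\[
\loc{g-g(x)}_\mu\lesssim q_\mu(|f|+q_\mu)^\alpha,\qquad
\loc{v-v(x)}_\nu\lesssim\min(q_\nu|f|^{-\alpha},q_\nu^{1-\alpha})\sim q_\nu(|f|+q_\nu)^{-\alpha}.
\]
Since $\nabla S_\mu=\sum_{\nu<\mu}\nabla\LP_\nu$, Lemma \ref{lem:loc}(2),(3) give
$O_\mu R^\perp v(x)\lesssim\sum_{\nu\le\mu}(\nu/\mu)\loc{v-v(x)}_\nu(x)$.
Together with \eqref{osc} this yields
\[
O_\mu g\;O_\mu R^\perp v\lesssim\sum_{\nu\le\mu}\frac\nu\mu\,q_\mu(q_\mu+q_\nu).
\]
So the left side of \eqref{p2} is $\lesssim\sum_\mu\mu^{4/3}\|q_\mu\|_{L^2}^2$. The Sobolev--Poincar\'e inequality for $H^{1/2}\subset L^4$ on the ball of centre $x$ and radius $r$, integrated in $x$, gives
\[
\int\bigl(\av_{|y|\le r}|\delta_yf(x)|^4\bigr)^{1/2}dx\lesssim
e(r):=r\int_{|y|\le2r}\|\delta_yf\|_{L^2}^2|y|^{-3}dy .
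\]
Hence $\|q_\mu\|_{L^2}^2\lesssim\sum_{j\ge0}2^{-6j}e(2^j/\mu)$. Finally $\sum_{r\in2^{\Z}}r^{-4/3}e(r)\lesssim\cD_*$ by \eqref{frac}.
\end{proof}

\subsection{The nonlinear term}
With $k\wedge l=k_1l_2-k_2l_1$, the symbol of $B$ is
\begin{equation}\label{symb}
\mathsf b(k,l)=\pi(k\wedge l)\bigl(|k|^{-1}-|l|^{-1}\bigr).
\end{equation}

\begin{lemma}\label{lem:B}
There are kernels $K=K_{\nu\mu\mu'}$ on $\R^2\times\R^2$ such that
\[
\LP_\nu B(\LP_\mu f,\LP_{\mu'}f')=\LP_\nu\iint K(y,y')\,\tau_y\LP_\mu f\;\tau_{y'}\LP_{\mu'}f'\,dy\,dy',
\qquad \|K\|_{L^1}\lesssim\frac{\nu^2}{\mu\vee\mu'} .
\]
Moreover $K=0$ unless the two largest of $\nu,\mu,\mu'$ are comparable. The same holds on $\R^2$ for all $\nu,\mu,\mu'\in2^{\Z}$.
\end{lemma}

\begin{proof}
The vanishing follows from the spectra. By symmetry let $\mu\ge\mu'$. If $\nu\ge\mu/64$, then $\nu\sim\mu$, and we use the kernels of $R^\perp$ and $\nabla$ localized to the two annuli. If $\nu<\mu/64$, put $n=k+l$, so that $\mathsf b=\pi(k\wedge n)(|k|^{-1}-|k-n|^{-1})$. Cut this off smoothly to $\mu/4\le|k|\le4\mu$ and $|n|\le4\nu$. The result is $\nu^2/\mu$ times a function of $(k/\mu,n/\nu)$ lying in a bounded subset of $C_c^\infty$. Its Fourier transform is the required kernel.
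\end{proof}

Let $0<\alpha<1/2$ and $1/p=1/p_1+1/p_2\le1$. Summing over $\mu,\mu'$ gives
\begin{equation}\label{bil}
\|\LP_\nu B(f,f')\|_{L^p}\lesssim\nu^{1+2\alpha}
\Bigl(\sup_\mu\mu^{-\alpha}\|\LP_\mu f\|_{L^{p_1}}\Bigr)
\Bigl(\sup_\mu\mu^{-\alpha}\|\LP_\mu f'\|_{L^{p_2}}\Bigr).
\end{equation}
With Bernstein's inequality, this shows that $B:H^{-s}\times H^{-s}\to H^{-3}$ is continuous. The same summation works with the norms $\sup_x\|\cdot\|_{L^p(\Omega)}$. On the spectrum of $\LP_\nu$, the operator $e^{-t\Lambda^{4/3}}$ is given by a kernel of $L^1$ norm $\lesssim e^{-ct\nu^{4/3}}$. Taking $\alpha=1/3$ we obtain
\begin{equation}\label{bilP}
\tn{I[B(F,F')]}_p\lesssim\tn F_{p_1}\tn{F'}_{p_2} .
\end{equation}

\section{An overview of the proof}\label{s3}

This section is heuristic and is not used later. We describe the case of $L^2$ energies.

Estimate \eqref{bilP} has the right scaling, but it bounds each moment by a higher one. To close it we must use that transport conserves energy. The energy of $u$ is infinite, so we look for a decomposition
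\begin{equation}\label{heur}
u=v+\sum_\la v_\la,\qquad\|v_\la\|_{(\la)}\lesssim a\la^{1/3},\qquad \sigma\ll a\ll1,
\end{equation}
where $v\in L^2$ and $v_\la$ may contain \emph{all} frequencies above $\la$. The last point is essential. A bump of width $1/\mu$ and height $Ka\mu^{1/3}$, with $K\gg1$, is too large for $v_\mu$. But it fits into $v_\la$ for $\la\approx K^{-3/2}\mu$, because its energy is then averaged over a larger square. Large bumps are rare, so there is room for nearly all of them. What does not fit is left in $v$.

Our functional $V(u)$ is essentially the least value of $\frac12\|v\|_{L^2}^2$ in \eqref{heur}. At the minimum, each $v_\la$ is the high-frequency part of the single function $g=V'(u)$, multiplied by a weight $\omega_\la$ which varies on the scale $1/\la$. This has three consequences.
\begin{enumerate}
\item[(A)] The dissipation $\cD$ of $V$ is a sum of positive weighted Dirichlet forms, one for each piece.
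\item[(B)] Transport within a piece conserves its energy, however large the piece is at fine scales. Only the fluxes at the scale $1/\la$ remain. Each contains a factor that is small by \eqref{heur}, and in total they are $O(a\cD)$.
\item[(C)] The Hessian of $V$ has roughly one eigenvalue of size $1/\omega_\la$ for each $\la$-square. That square contributes at least a multiple of $a^2/\omega_\la$ to $\cD$. So the It\^o correction is $O(\sigma^2a^{-2}\cD)$, plus a constant.
\end{enumerate}
Thus (A) dominates (B) and (C). To control the $p$th moment at frequency $\la_0$, we measure $v$ in $L^p$ and use only the pieces with $\la\ge\la_0$.

\section{Definition of the Lyapunov functional}\label{s4}

Fix an even $p\ge2$, a number $a\in(0,1]$, and dyadic $\la_0\le\la_1$. The dyadic numbers in $[\la_0,\la_1]$ are called \emph{levels}. Implicit constants will not depend on $a,\la_0,\la_1$. Put $\beta=a^{p-1}\la_1^{-2}$ and $p'=p/(p-1)$. Let $\varpi_\la$ be the probability density proportional to $(1+|\la x/L|^2)^{-10}$, where $L\ge1$ is an absolute constant chosen in Lemma \ref{lem:diss}.

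\begin{definition}
For $g\in L^2$ and a level $\la$, set
\begin{gather*}
h_\la=H_\la g,\qquad o_\la=(\varpi_\la*h_\la^2+\beta^2)^{1/2},\qquad
N_\la(g)=a\la^{1/3}\int(o_\la-\beta),\\
\omega_\la=a\la^{1/3}\varpi_\la*o_\la^{-1},\qquad w_\la=\omega_\la h_\la,\qquad v_\la=H_\la w_\la .
\end{gather*}
Let $N=\sum_\la N_\la$, summed over the levels, and define
\begin{equation}\label{V}
V(u)=\sup_{g\in L^2}\Bigl\{(u,g)-\frac1{p'}\|g\|_{L^{p'}}^{p'}-N(g)\Bigr\}.
\end{equation}
\end{definition}

Since $N\ge N(0)=0$, we have $0\le V(u)\le\|u\|_{L^p}^p/p$.

\begin{lemma}\label{lem:N}
\leavevmode
\begin{enumerate}
\item $N_\la$ is smooth, convex and translation invariant on $L^2$. Its gradient is $v_\la$ and its Hessian is the quadratic form
\begin{equation}\label{hess}
A_\la[f]=a\la^{1/3}\int\frac1{o_\la(x)}\min_{\ell\in\R}
\bigl\{\varpi_\la*|H_\la f-\ell h_\la|^2(x)+\ell^2\beta^2\bigr\}\,dx .
\end{equation}
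The minimizer $\ell_\la(x)$ satisfies $\ell_\la^2o_\la^2\le\varpi_\la*|H_\la f|^2$.
\item $o_\la$ and $\omega_\la$ are smooth $\la$-weights. With constants independent of $L$, we have $\omega_\la\sim a\la^{1/3}/o_\la$ and $|\nabla^j\omega_\la|\lesssim(\la/L)^j\omega_\la$ for $j=1,2$.
\item $\|w_\la\|_{(\la)}+\|v_\la\|_{(\la)}+\|R^\perp v_\la\|_{(\la)}\lesssim a\la^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $g\mapsto\varpi_\la*h_\la^2$ is a bounded quadratic map from $L^2$ to $L^\infty$, and $\beta>0$. So $N_\la$ is smooth. It is convex because $o_\la(x)$ is a Hilbert norm of $(h_\la,\beta)$. Differentiation gives the gradient and
\[
A_\la[f]=a\la^{1/3}\int o_\la^{-1}\bigl\{\varpi_\la*|H_\la f|^2-o_\la^{-2}(\varpi_\la*(h_\la H_\la f))^2\bigr\}.
\]
This is \eqref{hess}, with $\ell_\la=o_\la^{-2}\varpi_\la*(h_\la H_\la f)$. The bound on $\ell_\la$ is the Cauchy--Schwarz inequality.

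(2) Use $\varpi_\la(x+y)\le(1+\la|y|/L)^{20}\varpi_\la(x)$ and $|\nabla^j\varpi_\la|\lesssim(\la/L)^j\varpi_\la$.

(3) On a $\la$-square $Q$ we have $\av_Qh_\la^2\lesssim\inf_Qo_\la^2$. With (2) this bounds $w_\la$. Lemma \ref{lem:loc}(2) gives the other two bounds.
\end{proof}

We shall also use the identity
\begin{equation}\label{pair}
(v_\la,g)=\|h_\la\|_{\omega_\la}^2=a\la^{1/3}\int\bigl(o_\la-\beta^2/o_\la\bigr).
\end{equation}
Let $A=\sum_\la A_\la$. We identify this form with a bounded nonnegative operator on $L^2$.

\begin{lemma}\label{lem:V}
For $u\in H^2$ there is a unique $v\in H^2$ such that
\begin{equation}\label{dec}
u=v+\sum_\la v_\la,\qquad\text{where }v_\la\text{ is formed from }g=v^{p-1}.
\end{equation}
If $u$ is smooth, so is $v$. The functional $V$ is smooth on $H^2$. With $\Theta=(p-1)v^{p-2}$,
\[
V'(u)=g,\qquad V''(u)=\Theta^{1/2}\bigl(1+\Theta^{1/2}A\Theta^{1/2}\bigr)^{-1}\Theta^{1/2},
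\qquad 0\le V(u)-\tfrac1p\|v\|_{L^p}^p\lesssim a^p .
\]
\end{lemma}

\begin{proof}
Along a maximizing sequence in \eqref{V}, both $\|g\|_{L^{p'}}$ and $N(g)$ are bounded. The periodization of $\varpi_{\la_0}$ is bounded below, so the sequence is bounded in $L^2$. By weak compactness and strict concavity there is a unique maximizer $g$. It is characterized by \eqref{dec}, with $v=g^{1/(p-1)}$.

Let $\omega=\sum_\la\omega_\la$. Then $\sum_\la v_\la-\omega g$ is smooth, so $v+\omega v^{p-1}-u$ is smooth. The function $r\mapsto r+\omega(x)r^{p-1}$ has an inverse which is jointly smooth in its argument and in $x$. Hence $u\in H^n$ implies $v\in H^n$ for $n\ge2$.

Thus $v\mapsto v+N'(v^{p-1})$ is a smooth bijection of $H^2$. Its derivative $1+A\Theta$ is multiplication by $1+\omega\Theta$ plus a smoothing operator, so it is Fredholm of index zero. If $z+A\Theta z=0$, pairing with $\Theta z$ gives $\Theta z=0$, and then $z=0$. By the inverse function theorem, $v$ depends smoothly on $u$. Differentiating the value at the maximizer gives $V'=g$. Then $V''=\Theta(1+A\Theta)^{-1}$, which is the stated formula. Finally, by \eqref{pair},
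\[
V(u)-\tfrac1p\|v\|_{L^p}^p=\sum_\la a\la^{1/3}\int(\beta-\beta^2/o_\la),
\]
and each integrand lies in $[0,\beta]$.
\end{proof}

\section{Estimates of the Lyapunov functional}\label{s5}

Throughout this section $u$ is smooth and is decomposed as in \eqref{dec}. The generator of \eqref{moll} acts on $V$ by
\[
\cG V(u)=-(g,\Lambda^{4/3}u)+(g,R^\perp u\cdot\nabla u)+\frac{\sigma^2}2\Tr\bigl(\chi_\ve V''(u)\chi_\ve\bigr).
\]
Put
\[
\cD_*=(g,\Lambda^{4/3}v),\qquad\cD_\la=[h_\la]_{\omega_\la,\la}^2,\qquad
\cD=\cD_*+\sum_\la\cD_\la,\qquad Z=\|v\|_{L^p}+a\la_0^{1/3}.
\]

\begin{proposition}\label{prop:main}
For each even $p\ge2$ there are $\sigma_p,M,c,C>0$ with the following property. Let $0<\sigma\le\sigma_p$ and $a=M\sigma$, and suppose that the number of levels is at least the rank of $\chi_\ve$. Then
\[
\cG V(u)\le-c\,\cD+C\sigma^2\la_0^2Z^{p-2}.
\]
\end{proposition}

The proposition follows from Lemmas \ref{lem:diss}, \ref{lem:non} and \ref{lem:tr} below. Together they give
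\[
\cG V\le-(c-Ca-C\sigma^2a^{-2})\cD+C(a^3+\sigma^2)\la_0^2Z^{p-2},
\]
and we choose first $M$ large and then $\sigma_p$ small.

We record that \eqref{pair} and the choice of $\beta$ imply
\begin{equation}\label{L1}
a\sum_\la\la^{5/3}\int o_\la\lesssim\cD+a^p\le\cD+a^2\la_0^2Z^{p-2}.
\end{equation}

\subsection{Estimate of the dissipative term}

\begin{lemma}\label{lem:diss}
If $L$ is a large enough absolute constant, then $(g,\Lambda^{4/3}u)\gtrsim\cD$.
\end{lemma}

\begin{proof}
We must show $(g,\Lambda^{4/3}v_\la)\gtrsim\cD_\la$. By translation invariance, $\delta_yv_\la=N_\la'(\tau_yg)-N_\la'(g)$. By convexity, $(\delta_yg,\delta_yv_\la)\ge0$ for every $y$. So we may discard $|y|>1/\la$ in \eqref{frac}. For $|y|\le1/\la$, Lemma \ref{lem:N}(2) gives
\[
(\delta_yg,\delta_yv_\la)=\int\tau_y\omega_\la\,|\delta_yh_\la|^2+\int h_\la\,\delta_yh_\la\,\delta_y\omega_\la
\ge c\|\delta_yh_\la\|_{\omega_\la}^2-C\frac{\la^2|y|^2}{L^2}\|h_\la\|_{\omega_\la}^2 .
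\]
Hence $(g,\Lambda^{4/3}v_\la)\ge c\,\cE_{\omega_\la,\la}(h_\la)-CL^{-2}\cD_\la$, with $c,C$ independent of $L$. Now apply Lemma \ref{lem:wt}(2) and take $L$ large.
\end{proof}

This value of $L$ is fixed from now on.

\subsection{Estimate of the nonlinear term}

\begin{lemma}\label{lem:non}
$|(g,R^\perp u\cdot\nabla u)|\lesssim a\cD+a^3\la_0^2Z^{p-2}$.
\end{lemma}

\begin{proof}
Since $g=v^{p-1}$ and $R^\perp u$ is divergence free, $(g,R^\perp u\cdot\nabla v)=0$. Insert \eqref{dec} in what remains. In each term $(g,R^\perp v_\kappa\cdot\nabla v_\la)$, split $g$ at the smaller of the two levels. This gives $(g,R^\perp u\cdot\nabla u)=T_1+T_2+T_3$, where
\begin{gather*}
T_1=\sum_{\kappa,\la}(S_{\kappa\wedge\la}g,B(v_\kappa,v_\la)),\qquad
T_2=\sum_{\kappa\le\la}(h_\kappa,R^\perp v_\la\cdot\nabla v_\kappa),\\
T_3=\sum_{\kappa<\la}(h_\kappa,R^\perp v_\kappa\cdot\nabla v_\la)+\sum_\la(g,R^\perp v\cdot\nabla v_\la).
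\end{gather*}
Here $\kappa$ and $\la$ run over the levels.

For any smooth divergence-free field $b$, integration by parts gives $(h_\la,b\cdot\nabla w_\la)=\frac12\int h_\la^2\,b\cdot\nabla\omega_\la$. Therefore
\begin{equation}\label{F}
(h_\la,b\cdot\nabla v_\la)=(h_\la,b\cdot F_\la),\qquad
F_\la:=\tfrac12h_\la\nabla\omega_\la-\nabla S_\la w_\la .
\end{equation}
By Lemmas \ref{lem:N} and \ref{lem:wt}(3),
\begin{equation}\label{Fb}
\|F_\la\|_{(\la)}\lesssim a\la^{4/3},\qquad
[R^\perp v_\la]_{1/\omega_\la,\la}+\la^{-1}[F_\la]_{1/\omega_\la,\la}\lesssim\cD_\la^{1/2}.
\end{equation}
Step $j$ below treats $T_j$.

\medskip\noindent{\bf [Step 1]}
By symmetry let $\kappa\le\la$. The mean of $g$ does not contribute, so we replace $S_\kappa g$ by $\sum_{\nu<\kappa}\LP_\nu g$. For $\nu<\kappa$ we have $|\LP_\nu g|\lesssim\phi_\kappa*|\LP_\nu g|$, and hence
\[
\int|\LP_\nu g|\,|\tau_y\LP_\mu v_\kappa|\,|\tau_{y'}\LP_{\mu'}v_\la|
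\lesssim\|\LP_\nu g\|_{L^1}\|\LP_\mu v_\kappa\|_{(\kappa)}\|\LP_{\mu'}v_\la\|_{(\kappa)}
\lesssim a^2(\kappa\la)^{1/3}\|\LP_\nu g\|_{L^1}.
\]
The blocks vanish unless $\mu\ge\kappa/2$ and $\mu'\ge\la/2$. So in Lemma \ref{lem:B} only $\mu\sim\mu'\gtrsim\la$ occurs, and
\[
|(\LP_\nu g,B(v_\kappa,v_\la))|\lesssim a^2\nu^2\kappa^{1/3}\la^{-2/3}\|\LP_\nu g\|_{L^1}.
\]
Summing over $\la$ and then over $\kappa$ gives
\[
|T_1|\lesssim a^2\sum_{\nu<\la_1}\nu^2(\nu\vee\la_0)^{-1/3}\|\LP_\nu g\|_{L^1}.
\]
For $\nu\ge\la_0$ we use $\|\LP_\nu g\|_{L^1}\lesssim\|h_\nu\|_{L^1}\le\int o_\nu$ and \eqref{L1}. By \eqref{p1}, the terms with $\nu<\la_0$ add up to at most $Ca^2\la_0\cD_*^{1/2}Z^{p/2-1}$. Both contributions are $\lesssim a\cD+a^3\la_0^2Z^{p-2}$.

\medskip\noindent{\bf [Step 2]}
By \eqref{F}, the terms of $T_2$ are $(h_\kappa,R^\perp v_\la\cdot F_\kappa)$. Let $P_\kappa=S_{2\kappa}$, and let $P_\mu=\LP_\mu$ for $\mu>\kappa$. By Lemma \ref{lem:wt}(1) and \eqref{Fb},
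\[
\|P_\mu h_\kappa\|_{\omega_\kappa}+\kappa^{-1}\|P_\mu F_\kappa\|_{1/\omega_\kappa}\lesssim\mu^{-2/3}\cD_\kappa^{1/2}.
\]
Expand $h_\kappa$ and $F_\kappa$ in these blocks. A pair of blocks with indices $\mu\le\mu'$, in either order, contributes only if $\mu'\ge\la/8$, because $v_\la$ has spectrum in $\{|k|\ge\la/2\}$. Apply Lemma \ref{lem:loc}(4) at the frequency $\mu\vee\la$ with $z=R^\perp v_\la$. Then use the Cauchy--Schwarz inequality and \eqref{wt}. We get
\[
|(h_\kappa,R^\perp v_\la\cdot F_\kappa)|
\lesssim a\la^{1/3}\kappa\cD_\kappa\sum_{\substack{\kappa\le\mu\le\mu'\\ \mu'\ge\la/8}}
\Bigl(1+\frac\mu\la\Bigr)(\mu\mu')^{-2/3}
\lesssim a\Bigl(\frac\kappa\la\Bigr)^{1/3}\cD_\kappa .
\]
Hence $|T_2|\lesssim a\cD$.

\medskip\noindent{\bf [Step 3]}
Let $b$ be smooth and divergence free, and let $f$ be smooth with $H_\la f=h_\la$. We claim that
\begin{equation}\label{claim}
|(f,b\cdot\nabla v_\la)|\lesssim a\sum_{\mu\ge\la}\Bigl(\frac\la\mu\Bigr)^{1/3}J_\mu,
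\qquad J_\mu:=\mu^{4/3}\int O_\mu f\;O_\mu b .
\end{equation}
We treat $H_\la b$ and $b'=S_\la b$ separately. By \eqref{F},
\[
(f,H_\la b\cdot\nabla v_\la)=(H_\la f,H_\la b\cdot F_\la)-(v_\la,H_\la b\cdot\nabla S_\la f).
\]
The second term is $O(aJ_\la)$ by Lemma \ref{lem:loc}(4). In the first term write
\[
H_\la f\,H_\la b=\sum_{\mu\ge\la}\bigl(\LP_\mu f\,H_\mu b+H_{2\mu}f\,\LP_\mu b\bigr).
\]
By Lemma \ref{lem:loc}(4), \eqref{osc} and \eqref{Fb}, the summand of index $\mu$ contributes at most $C(\mu/\la)a\la^{4/3}\mu^{-4/3}J_\mu$, as required.

For $b'$ we rearrange the same identity as
\begin{equation}\label{low}
(f,b'\cdot\nabla v_\la)=\frac12\int h_\la^2\,b'\cdot\nabla\omega_\la
+\bigl(w_\la,\,S_\la(b'\cdot\nabla f)-b'\cdot\nabla S_\la f\bigr).
\end{equation}
We show that both terms involve only increments of $b'$. By Lemma \ref{lem:loc}(1) we have $\loc{\delta_yb'}_\la\lesssim\la|y|(1+\la|y|)^7O_\la b$. So for every $f'$, Lemma \ref{lem:loc}(4) gives
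\begin{equation}\label{inc}
\int|w_\la|\,|\delta_yb'|\,|f'|\lesssim a\la^{4/3}|y|(1+\la|y|)^7\int\loc{f'}_\la\,O_\la b .
\end{equation}

The commutator in \eqref{low} does not change if $f$ is replaced by $S_{4\la}f$. It therefore equals $\int\check\zeta_\la(y)\,\delta_yb'\cdot\tau_y\nabla S_{4\la}f\,dy$, where $\check\zeta_\la$ is the kernel of $S_\la$. Since $\loc{\tau_y\nabla S_{4\la}f}_\la\lesssim\la(1+\la|y|)^7O_\la f$, its contribution is $O(aJ_\la)$ by \eqref{inc}.

The first integral in \eqref{low} equals
\[
a\la^{1/3}\iint h_\la(x)^2\,\frac{b'(x)\cdot\nabla\varpi_\la(y)}{o_\la(x-y)}\,dy\,dx .
\]
If $b'(x)$ is replaced by $b'(x-y)$, the double integral becomes
\[
-\int o_\la^{-1}\,b'\cdot\nabla(o_\la^2)=-2\int b'\cdot\nabla o_\la=0 .
\]
So we may replace $b'(x)$ by $-\delta_{-y}b'(x)$. Also $a\la^{1/3}/o_\la(x-y)\lesssim(1+\la|y|)^{10}\omega_\la(x)$. By \eqref{inc} with $f'=h_\la$, the integral is bounded by a constant times
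\[
aJ_\la\int|y|\,|\nabla\varpi_\la(y)|\,(1+\la|y|)^{17}dy\lesssim aJ_\la .
\]
This proves \eqref{claim}.

Apply \eqref{claim} to $(f,b)=(h_\kappa,R^\perp v_\kappa)$ and sum over $\la>\kappa$. By the Cauchy--Schwarz inequality, Lemma \ref{lem:wt}(1) and \eqref{Fb}, the sum is bounded by a constant times
\[
a\sum_{\mu\ge\kappa}J_\mu\lesssim a\,[h_\kappa]_{\omega_\kappa,\kappa}[R^\perp v_\kappa]_{1/\omega_\kappa,\kappa}\lesssim a\cD_\kappa .
\]
For $(f,b)=(g,R^\perp v)$, the sum over all levels is $O(a\cD_*)$ by \eqref{p2}. Hence $|T_3|\lesssim a\cD$.
\end{proof}

\subsection{Estimate of the It\^o correction}

\begin{lemma}\label{lem:tr}
If the number of levels is at least the rank of $\chi_\ve$, then
\[
\Tr\bigl(\chi_\ve V''(u)\chi_\ve\bigr)\lesssim a^{-2}\cD+\la_0^2Z^{p-2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:V}, the nonzero eigenvalues of $\chi_\ve V''\chi_\ve$ are the nonzero min-max values of
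\begin{equation}\label{ray}
\frac{\|\chi_\ve f\|_{L^2}^2}{\|z\|_{L^2}^2+A[f]},\qquad f=\Theta^{1/2}z,\quad z\in L^2 .
\end{equation}
For a level $\la$ and a $\la$-square $Q\subset\T^2$, put $o_Q=\av_Qo_\la$ and $t_Q=o_Q/(a\la^{1/3})$. Let $A_Q[f]$ be the part of the integral \eqref{hess} over $Q$, so that $A=\sum_QA_Q$. For $x,x'\in Q$ we have $\varpi_\la(x-x')\gtrsim|Q|^{-1}$ and $o_\la(x)\sim o_Q$. Therefore
\begin{equation}\label{AQ}
\av_{x\in Q}\|H_\la f-\ell_\la(x)h_\la\|_{L^2(Q)}^2\lesssim t_QA_Q[f].
\end{equation}

Let $\eta$ be the reciprocal of a large integer, fixed below. Given $t>0$, let $E=\{\Theta>t\}$. Call a $\la_0$-square $Q$ \emph{quiet} if
\begin{equation}\label{quiet}
t_Q\le t,\qquad|Q\cap E|\le\eta^2|Q|,\qquad\int_{Q\cap E}h_{\la_0}^2\le\eta^2o_Q^2|Q| .
\end{equation}
Let $n(t)$ be the number of $\la_0$-squares that are not quiet, plus the number of squares of all levels with $t_Q>t$.

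\medskip\noindent{\bf [Step 1]}
We show that at most $Cn(t)$ eigenvalues exceed $Ct$. If $n(t)$ is at least the number of levels, this follows from the assumption on the rank. Otherwise no nested chain of squares with $t_Q>t$ runs through all the levels. Start from the $\la_0$-squares that are not quiet, and divide a square into four as long as $t_Q>t$. The process ends with at most $4n(t)$ squares, each belonging to some level and satisfying $t_Q\le t$. Together with the quiet squares they partition $\T^2$.

Let $Q$ be one of the final squares, of level $\la$, and cut it into $\eta^{-2}$ equal subsquares. We require that $S_\la f$ vanish at their centres and that $\int_Qh_\la H_\la f=0$. These are linear conditions on $z$, and there are at most $8\eta^{-2}n(t)$ of them in total. Let $\cM$ be the Hardy--Littlewood maximal operator. We have
\[
\sup_Q\bigl(|S_\la f|+\la^{-1}|\nabla S_\la f|\bigr)\lesssim\inf_Q\cM f,
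\]
so the conditions give $|S_\la f|\lesssim\eta\cM f$ on $Q$. By orthogonality and \eqref{AQ}, they also give $\|H_\la f\|_{L^2(Q)}^2\lesssim tA_Q[f]$. Hence
\[
\|f\|_{L^2(Q)}^2\lesssim tA_Q[f]+\eta^2\|\cM f\|_{L^2(Q)}^2 .
\]

Now let $Q$ be quiet and $\la=\la_0$. Clearly $\|f\|_{L^2(Q\setminus E)}^2\le t\|z\|_{L^2(Q)}^2$. On $Q\cap E$ write
\[
f=S_\la f+(H_\la f-\ell_\la(x)h_\la)+\ell_\la(x)h_\la
\]
and average over $x\in Q$. By \eqref{AQ}, \eqref{quiet} and the bound on $\ell_\la$,
\[
\|f\|_{L^2(Q\cap E)}^2\lesssim\eta^2\|\cM f\|_{L^2(Q)}^2+tA_Q[f]+\eta^2\int_Q\varpi_\la*|H_\la f|^2 .
\]

Summing over the partition and using the maximal theorem, we get
\[
\|f\|_{L^2}^2\le Ct\bigl(\|z\|_{L^2}^2+A[f]\bigr)+C\eta^2\|f\|_{L^2}^2,
\]
with $C$ independent of $\eta$. Fix $\eta$ with $C\eta^2\le1/2$. Since $|\chi|\le1$, the quotient \eqref{ray} is at most $2Ct$ on a subspace of codimension $O(n(t))$. The min-max principle proves the assertion.

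\medskip\noindent{\bf [Step 2]}
By Step 1 the trace is $\lesssim\int_0^\infty n(t)\,dt$. The squares with $t_Q>t$ contribute at most twice
\[
\sum_Qt_Q=a^{-1}\sum_\la\la^{5/3}\int o_\la\lesssim a^{-2}\cD+\la_0^2Z^{p-2},
\]
by \eqref{L1}. It remains to consider the last two conditions in \eqref{quiet}. If $p=2$, they hold for all $t\ge1$, so they contribute at most $\la_0^2$.

Let $p>2$, and write $\la=\la_0$ and $h=h_\la$. The second condition can fail only for $t\lesssim\av_Q\Theta$, and $\sum_Q\av_Q\Theta\lesssim\la^2Z^{p-2}$. We have $\Theta\sim|g|^\gamma$ with $\gamma=(p-2)/(p-1)$. By Chebyshev's inequality the third condition can fail only if
\[
t^{1/\gamma}\lesssim o_Q^{-1}(\av_Qg^2h^2)^{1/2}\lesssim\inf_Q\cM g+e_Q,
\qquad e_Q:=o_Q^{-1}(\av_Qh^4)^{1/2}.
\]
In the last step we used $g=S_\la g+h$. The maximal theorem gives
\[
\sum_Q\bigl(\inf_Q\cM g\bigr)^\gamma\lesssim\la^2\|g\|_{L^{p'}}^\gamma\le\la^2Z^{p-2}.
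\]
The embedding $H^{2/3}(Q)\subset L^4(Q)$ reads
\[
(\av_Qh^4)^{1/2}\lesssim\la^2\int_Qh^2+\la^{2/3}\int_Q\int_{|y|\le1/\la}|\delta_yh|^2|y|^{-10/3}dy\,dx .
\]
Put $d=a\la^{1/3}$. Since $o_Q^{-1}\sim\omega_\la/d$ on $Q$, we get $\sum_Qe_Q\lesssim\la^{2/3}\cD_\la/d$. Finally $e_Q^\gamma\le e_Q/d+d^{p-2}$, as one sees by comparing $e_Q$ with $d^{p-1}$. Thus $\sum_Qe_Q^\gamma\lesssim a^{-2}\cD_\la+\la^2Z^{p-2}$.
\end{proof}

\section{Probabilistic part: removal of the mollifier}\label{s6}

For fixed $\ve$, equation \eqref{moll} falls under the standard theory for dissipation of order greater than one \cite{CW,Res,RZZ}. Its stochastic convolution is a continuous path of trigonometric polynomials. After subtracting it, the positivity of $\Lambda^{4/3}$ and Gronwall's lemma bound every $L^q$ norm, $2\le q<\infty$, on finite time intervals. For $q>6$ such a bound controls all higher norms. So $u^\ve$ is global, adapted and smooth in $x$. By Lemma \ref{lem:V} and It\^o's formula,
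\begin{equation}\label{ito}
dV(u^\ve_t)=\cG V(u^\ve_t)\,dt+\sigma(\chi_\ve g_t,dW_t).
\end{equation}
In this section $a=M\sigma$. We take $\la_1$ so large that Proposition \ref{prop:main} applies and that $\chi(\ve k)=0$ for $|k|\ge\la_1/2$. No constant depends on this choice.

\subsection{Proof of Theorem \ref{thm1}}
Take $p=2$ and $\la_0=1$. Then $g=v$ has mean zero, so $\cD_*\ge\|v\|_{L^2}^2$. Proposition \ref{prop:main} and Lemma \ref{lem:V} give
\[
\cG V\le-cV+C\sigma^2,\qquad\|\chi_\ve g\|_{L^2}^2\le2V .
\]
Since $S_\mu v_\la=0$ for $\la>\mu$, Lemma \ref{lem:N}(3) gives
\begin{equation}\label{coer}
\|u\|_\cB^2\lesssim V(u)+\sigma^2 .
\end{equation}

We next bound $V(u_0^\ve)$. Write $u_0=f+f'$, where $f\in L^2$ and $f'$ is a high-frequency tail of the $\cC^\alpha$ part. Since $\alpha>-1/3$, we can arrange that $\LP_1f'=0$ and $\|\LP_{2\la}\chi_\ve f'\|_{L^\infty}\le a\la^{1/3}$ for all $\la$ and $\ve$. Then for every $g\in L^2$,
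\[
(\chi_\ve f',g)=\sum_{\la\le\la_1}(\LP_{2\la}\chi_\ve f',h_\la)\le\sum_{\la\le\la_1}a\la^{1/3}\int o_\la\le N(g)+Ca^2 .
\]
Hence $V(u_0^\ve)\le\frac12\|f\|_{L^2}^2+C\sigma^2$.

Let $\Phi_t=\exp(\eta\sigma^{-2}V(u^\ve_t))$ with $\eta=c/2$. By \eqref{ito}, its drift is at most
\[
\Phi\bigl(-(c\eta-\eta^2)\sigma^{-2}V+C\eta\bigr)\le-\Phi+C''
\]
for an absolute constant $C''$. After localization this gives $\E\Phi_t\le e^{-t}\Phi_0+C''$. With \eqref{coer} we obtain \eqref{gauss}.

By \eqref{ito} and Doob's inequality, $\E\sup_{[t,t+1]}\|u^\ve\|_\cB^2$ is then bounded uniformly in $t$ and $\ve$. By the equation and \eqref{bil}, so is the expectation of the $C^{1/3}([t,t+1],H^{-3})$ norm of $u^\ve$. The embedding $\cB\subset H^{-s}$ is compact, so the Arzel\`a--Ascoli theorem and interpolation give tightness.

The map $u\mapsto W$ in \eqref{weak} is continuous from $C([0,\infty),H^{-s})$ to $C([0,\infty),H^{-3})$, and it sends $u^\ve$ to $\chi_\ve W$. The latter converges in law to a cylindrical Wiener process. Independence is preserved under convergence in law. So every limit point is a solution, and its initial value is $u_0$. It satisfies \eqref{gauss} by lower semicontinuity.
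\qed

\subsection{Moments at every scale}

\begin{proposition}\label{prop:mom}
Let $p\ge2$ be even, $\sigma\le\sigma_p$ and $u_0=0$. For all $\ve$, $T$ and $\la$,
\[
\frac1T\,\E\int_0^T\|S_\la u^\ve_t\|_{L^p}^p\,dt\lesssim\sigma^p\la^{p/3}.
\]
\end{proposition}

\begin{proof}
Write $u=u^\ve$. Let $T_n$ be the minimum of $T$ and the first time at which $\|u_t\|_{H^2}\ge n$. Put $\|F\|^p=T^{-1}\E\int_0^{T_n}\|F_t\|_{L^p}^pdt$. Use the functional with $\la_0=\la$. Then $\|v\|\le\|u\|<\infty$. Take expectations in \eqref{ito} and recall that $V\ge V(0)=0$. Proposition \ref{prop:main}, \eqref{p1} and H\"older's inequality give
\begin{equation}\label{Hv}
\|H_\la v\|^p\lesssim(\sigma\la^{1/3})^2\bigl(\|v\|+\sigma\la^{1/3}\bigr)^{p-2}.
\end{equation}
We have $S_\la(u-v)=S_\la v_\la$ and $\LP_\la(u-v)=\LP_\la(v_\la+v_{2\la})$. By Lemmas \ref{lem:loc} and \ref{lem:N}(3), both are $O(\sigma\la^{1/3})$ in $L^\infty$. Hence
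\[
\|v\|\le\|H_\la v\|+\|S_\la u\|+C\sigma\la^{1/3},\qquad
\|\LP_\la u\|\lesssim\|H_\la v\|+\sigma\la^{1/3}.
\]
Insert the first bound in \eqref{Hv} and use Young's inequality. For every $\eta>0$ we get $\|H_\la v\|\le\eta\|S_\la u\|+C_\eta\sigma\la^{1/3}$. For small $\eta$ the second bound then yields
\[
\|S_{2\la}u\|\le2^{1/4}\|S_\la u\|+C\sigma\la^{1/3}.
\]
This holds for every $\la$, and $S_1u=0$. By induction $\|S_\la u\|\lesssim\sigma\la^{1/3}$. Let $n\to\infty$.
\end{proof}

\section{Relation between stationary solutions and the perturbation series}\label{s7}

We prove the three parts of Theorem \ref{thm2} in turn.

\begin{proof}[Proof of existence and of $(1)$]
The bounds used for tightness in Section \ref{s6} are uniform over unit time intervals. So the laws of $u^\ve_{\vartheta+\cdot}$ are tight. On any compact time interval this process solves \eqref{moll}, with the shifted noise, with probability tending to one as $T\to\infty$. As before, every limit point is a solution on $\R$. The laws are invariant under spatial translations, and a fixed time shift changes them by $O(1/T)$ in total variation. This proves (1).
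\end{proof}

\begin{proof}[Proof of $(2)$]
The case $n=0$ follows from Proposition \ref{prop:mom}, translation invariance and Fatou's lemma. Apply Duhamel's formula to $\LP_\la u$ on $[r,t]$ and let $r\to-\infty$. Since $\tn u_2<\infty$, we obtain
\[
u=\sigma Y_1+I[B(u,u)].
\]
The field $Y_1$ is Gaussian, with $\E|\LP_\la Y_1|^2\lesssim\sum_{0<|k|\le2\la}|k|^{-4/3}\lesssim\la^{2/3}$. By \eqref{bilP}, $\tn{Y_j}_p<\infty$ for all $j$ and $p$. Put $u^{(n)}=\sum_{j\le n}\sigma^jY_j$. Then
\[
u-u^{(n+1)}=I[B(u-u^{(n)},u+u^{(n)})]
+\sum_{\substack{i,j\le n\\ i+j\ge n+2}}\sigma^{i+j}I[B(Y_i,Y_j)].
\]
By \eqref{bilP}, the assertions for $(n,2p)$ and $(0,2p)$ imply the assertion for $(n+1,p)$.
\end{proof}

\begin{proof}[Proof of $(3)$]
Let $\gamma_k=(2\pi|k|)^{4/3}$. The Fourier coefficients of $Y_1$ satisfy
\[
\E\,\hat Y_1(t,k)\hat Y_1(r,-k)=\frac{e^{-\gamma_k|t-r|}}{2\gamma_k}.
\]
For nonzero $k,l,m$ with $k+l+m=0$, Wick's formula gives
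\[
\E\,\hat Y_1(t,k)\hat Y_1(t,l)\hat Y_2(t,m)=\frac{\mathsf b(k,l)}{2\gamma_k\gamma_l(\gamma_k+\gamma_l+\gamma_m)} .
\]
Odd moments of $Y_1$ vanish. So (2), with $n=2$ and $p=3$, shows that the expectation in (3) equals
\begin{equation}\label{third}
\sigma^4\la^{-1}\sum_{k+l+m=0}\psi_1(k/\la)\psi_2(l/\la)\psi_3(m/\la)\,\Gamma(k,l,m)+O(\sigma^5),
\end{equation}
uniformly in $\la$, where
\[
\Gamma(k,l,m)=\frac{\mathsf b(k,l)\gamma_m+\mathsf b(l,m)\gamma_k+\mathsf b(m,k)\gamma_l}
{2\gamma_k\gamma_l\gamma_m(\gamma_k+\gamma_l+\gamma_m)} .
\]
The function $\Gamma$ is even and homogeneous of degree $-3$. Hence the coefficient of $\sigma^4$ in \eqref{third} is a Riemann sum. As $\la\to\infty$ it tends to
\[
\Gamma_\infty=\iint\psi_1(k)\psi_2(l)\psi_3(-k-l)\,\Gamma(k,l,-k-l)\,dk\,dl .
\]

Since $k\wedge l=l\wedge m=m\wedge k$, formula \eqref{symb} shows that the numerator of $\Gamma$ is $\pm\pi(k\wedge l)$ times the determinant with rows $(1,|j|^{-1},\gamma_j)$, $j=k,l,m$. The points $(|j|^{-1},\gamma_j)$ lie on a strictly convex curve. So the determinant is nonzero when the three lengths are distinct. In particular $\Gamma\ne0$ at
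\[
k^{(1)}=(3,0),\qquad k^{(2)}=(0,4),\qquad k^{(3)}=(-3,-4).
\]
Choose $\psi_i\ge0$ even, positive at $k^{(i)}$, and supported very close to $\pm k^{(i)}$. Only triples close to $\pm(k^{(1)},k^{(2)},k^{(3)})$ contribute, so $\Gamma_\infty\ne0$. Changing the sign of $\psi_1$ if necessary, we have $\Gamma_\infty>0$. Now (3) follows from \eqref{third} if $\sigma_0$ is small enough.
\end{proof}

\section{Scaling limit on the plane}\label{s8}

In this section frequencies range over $2^{\Z}$, also in the definition of $\tn\cdot_p$. A \emph{field on the plane} is a family of random variables $U(t,f)$, indexed by $t\in\R$ and Schwartz functions $f$ on $\R^2$. It is required to be linear in $f$ and continuous in $L^2(\Omega)$, with $\tn U_4<\infty$ and $U=\sum_\la\LP_\la U$. For such a field we define
\begin{equation}\label{series}
\Lambda^{4/3}U=\sum_\la\Lambda^{4/3}\LP_\la U,\qquad
B(U,U)=\sum_{\nu,\mu,\mu'}\LP_\nu B(\LP_\mu U,\LP_{\mu'}U).
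\end{equation}
By Lemma \ref{lem:B}, these series converge absolutely in $L^2(\Omega)$ when tested against $f$. The convergence is uniform over fields with a common bound on $\tn U_4$. We call $U$ a solution if it satisfies \eqref{weak} and the independence condition of Definition \ref{def:sol}, with $W$ cylindrical on $L^2(\R^2)$.

\begin{proof}[Proof of Theorem \ref{thm3}]
We may assume $\sigma_0\le\sigma_{0,4}$. Let $u$ be a stationary limit. For $0<r\le1$ put $U^r(t,x)=r^{1/3}u(r^{4/3}t,rx)$. By Theorem \ref{thm2}(2), $\tn{U^r}_4\lesssim\sigma$. The field $U^r$ satisfies \eqref{weak} with a Wiener process $W^r$ for which
\begin{equation}\label{cov}
\E\,W^r_t(f)^2=|t|\,r^2\sum_{k\in\Z^2\setminus\{0\}}|\hat f(rk)|^2\longrightarrow|t|\,\|f\|_{L^2(\R^2)}^2\qquad(r\to0).
\end{equation}
Uniformly in $r$ we therefore have
\begin{equation}\label{equi}
\begin{gathered}
\|U^r(t,f)\|_{L^4(\Omega)}\lesssim\sum_\la\la^{1/3}\|\LP_\la f\|_{L^1},\\
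\|\LP_\la U^r(t,x)-\LP_\la U^r(t',x)\|_{L^2(\Omega)}\le C_\la|t-t'|^{1/2}\qquad(|t-t'|\le1).
\end{gathered}
\end{equation}
The second bound comes from the equation.

Let $(U_n,W_n)$ be $(U^r,W^r)$ with $r$ chosen at random, independently of $u$, so that $\log(1/r)$ is uniform on $[n,2n]$. By \eqref{equi}, these families are equicontinuous in $L^2(\Omega)$ as functions of $(t,f)$. A diagonal argument gives a subsequence whose finite-dimensional distributions converge to those of a pair $(U,W)$. The bounds pass to the limit, so $U$ is a field on the plane.

Given $r$, the increments of $W_n$ after time $t$ are Gaussian and independent of the past of $U_n$. By \eqref{cov}, their covariances converge uniformly over the possible values of $r$. Hence $W$ is a cylindrical Wiener process on $L^2(\R^2)$, with increments independent of the past of $U$.

To pass to the limit in \eqref{weak}, test it against $f$. Truncate the series \eqref{series}, express each quadratic term by Lemma \ref{lem:B}, and replace the integrals in space and time by finite Riemann sums. By \eqref{equi}, the error can be made arbitrarily small in $L^1(\Omega)$, uniformly in $n$ and also for $U$. What remains is a polynomial in finitely many values of the fields. So $(U,W)$ satisfies \eqref{weak}.

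The law of $U$ is translation invariant because that of $U_n$ is. A fixed scaling \eqref{scal} shifts $\log(1/r)$ by a constant, and so it changes the law of $U_n$ by $O(1/n)$ in total variation. Hence the law of $U$ is scale invariant.

Finally, the $L^4$ bound lets us pass to the limit in first and third moments. We have $\E u=0$, because $u$ is translation invariant with zero spatial mean. Thus $\E U=0$, while Theorem \ref{thm2}(3) gives $\E\prod_{i=1}^3\psi_i(D)U(0,0)\ge c\sigma^4>0$. A centred Gaussian field has vanishing third moments, so $U$ is not Gaussian.
\end{proof}

\end{document}
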